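\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{remark}{Remark}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\Qb{\overline{\QQ}}
\def\Zb{\overline{\ZZ}}
\def\mG{\mathcal{G}}
\def\bH{\mathbf{H}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\m{\mathfrak{m}}
\def\rr{\mathfrak{r}}
\def\ssl{\mathfrak{sl}}
\def\sso{\mathfrak{so}}
\def\ssp{\mathfrak{sp}}
\def\eps{\varepsilon}
\def\dR{\mathrm{dR}}
\def\der{\mathrm{der}}
\def\cris{\mathrm{cris}}
\def\exc{\mathrm{exc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
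\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\AST}{AST}
\def\topic#1{\par\medskip\noindent\textbf{#1.}\quad}
\def\step#1{\par\smallskip\noindent\emph{#1.}\ }

\begin{document}
\title[Algebraic Sato--Tate without Mumford--Tate]
{The algebraic Sato--Tate conjecture\\ without the Mumford--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11F80, 14F20}
\keywords{Algebraic Sato--Tate conjecture, Mumford--Tate conjecture,
abelian varieties, independence of $\ell$}

\begin{abstract}
Cantoral-Farf\'an and Commelin deduced the algebraic Sato--Tate conjecture
for an abelian variety~$A$ from the Mumford--Tate conjecture.
We prove, with no hypothesis on~$A$, that its $\ell$-adic monodromy groups,
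with all their components, have a common model over~$\Qb$.
Hence the Sato--Tate group of~$A$ does not depend on~$\ell$.

The model descends to~$\QQ$ under a parity condition that follows from the
Mumford--Tate conjecture, and that can be checked in many cases where that
conjecture is open. For example, the algebraic Sato--Tate conjecture holds
whenever $\End(A_{\bar k})=\ZZ$.
\end{abstract}

\maketitle

\section{Introduction}

To state the Sato--Tate conjecture for an abelian variety one needs a compact
Lie group. Serre~\cite{SerreNp} builds it from the $\ell$-adic monodromy group,
after choosing a prime~$\ell$ and an embedding $\QQ_\ell\to\CC$.
The algebraic Sato--Tate conjecture of Banaszak and Kedlaya~\cite{BK1,BK2,BK3}
predicts that these monodromy groups come from a single group over~$\QQ$,
so that the choices do not matter. The groups are in general disconnected,
and the distribution of Frobenius depends on all their components.

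Cantoral-Farf\'an and Commelin~\cite{CC} proved that for an abelian motive
the Mumford--Tate conjecture is equivalent to the motivic Sato--Tate conjecture,
and so implies the algebraic one.

\topic{Main result}
We remove the Mumford--Tate conjecture from this implication for abelian varieties.
Over~$\Qb$ the algebraic Sato--Tate conjecture holds for every abelian variety.
Over~$\QQ$ it holds under a parity condition~$(*)$, which only concerns certain
simple factors at which the Mumford--Tate conjecture would fail.
We do not prove the Mumford--Tate conjecture, and we have not been able to
remove~$(*)$.

Section~2 describes the position of the connected monodromy group in the
Mumford--Tate group; the main step is a $p$-adic transcendence argument.
Section~3 states the conjecture and the theorem, compares the other components,
and carries out the descent to~$\QQ$.
Section~4 lists the cases obtained and compares them with the literature.

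\section{Preliminaries}

Let $k\subset\CC$ be a finitely generated field, $\bar k$ its algebraic closure
in~$\CC$, and $\Gamma_k=\Gal(\bar k/k)$.
Let $A$ be a polarised abelian variety over~$k$, and put $V=H_1(A(\CC),\QQ)$.
Let $\mG\subset\GSp(V)$ be the motivic Galois group of~$A$.
Its identity component is the Mumford--Tate group~$G$.
The Galois representation $\rho_\ell$ takes values in $\mG(\QQ_\ell)$, and
the induced map $\Gamma_k\to\pi_0\mG$ is surjective and independent of~$\ell$
\cite{Del82,CC}.
Let $G_{\ell,k}$ be the Zariski closure of $\rho_\ell(\Gamma_k)$.
We write $D=G^\der$ and $\g=\Lie D_\CC$, and $Z$ is the connected centre of~$G$.

A \emph{realisation} is a prime~$\ell$ together with an isomorphism
$\Qb_\ell\cong\CC$. It gives a homomorphism $\rho\colon\Gamma_k\to\mG(\CC)$.
We denote the Zariski closure of its image by~$\tilde H$,
and we put $H=\tilde H^\circ$ and $\h=\Lie H^\der\subset\g$.

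\topic{Known results}
In the rest of this section $k$ is a number field.
\begin{enumerate}[label=(F\arabic*)]
\item The group $H$ is reductive and has the same commutant in $\End(V_\CC)$
as~$G$ \cite{Faltings}. Moreover $H=Z_\CC\cdot H^\der$ \cite[Thm.~1.3.1]{Vasiu}.
\item Each simple ideal of~$\h$ is of classical type, and its nontrivial
irreducible submodules in~$V_\CC$ are minuscule \cite[Cor.~5.11]{Pink}.
\item The kernel of $\Gamma_k\to\pi_0G_{\ell,k}$ is independent of~$\ell$.
If $G_{\ell,k}$ is connected, then for a density one set of places~$v$
the Frobenius generates a Zariski dense subgroup of a maximal torus of
$G_{\ell,k}$, for every $\ell$ prime to~$v$ \cite{SerreRibet,LP}.
We call these places \emph{generic}.
\item For large~$\ell$ the closure of $G_{\ell,k}^\circ$ in $\GL(T_\ell A)$
is reductive over~$\ZZ_\ell$ \cite[Th\'eor\`eme~1]{Wint}.
\item Milne's rationality conjecture, proved in~\cite{OAI}:
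at a place of good reduction of an abelian variety, the pairing of a rational
Hodge class with a complementary product of divisor classes on the reduction
is the same rational number for all $\ell$ prime to the place.
\end{enumerate}

\begin{lemma}\label{frob}
Let $\sigma\in\Gamma_k$ be a Frobenius element at a place of good reduction,
and let $\rho,\rho'$ come from two realisations prime to that place.
Then $\rho(\sigma)$ and $\rho'(\sigma)$ are conjugate under $G(\CC)$.
\end{lemma}

\begin{proof}
The polynomials on $\End(V)$ that are invariant under conjugation by~$G$
are spanned by the functions $x\mapsto\langle t,x^{\otimes n}\rangle$,
with $t$ a Hodge class on $A^{2n}$.
The element $\sigma$ acts as the Frobenius endomorphism of the reduction~$A_v$,
which the polarisation turns into a divisor class on~$A_v^2$.
By~(F5), all invariants agree on $\rho(\sigma)$ and $\rho'(\sigma)$.
These elements are semisimple, so their $G$-orbits are closed, hence equal.
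\end{proof}

\topic{Admissible modules}
Let $U$ be a nontrivial irreducible module for a simple ideal of~$\g$.
We call $U$ \emph{admissible} if all $\Aut(\CC)$-conjugates of the Hodge
cocharacter~$\mu$ have weights in $\{-1,0,1\}$ on $\End(U)$.
Every irreducible $\g$-submodule of~$V_\CC$ is a tensor product of admissible modules.
We call a geometrically simple abelian variety \emph{primitive} if each of these
products has exactly one factor.

By a construction of Deligne \cite[2.3.7--2.3.10]{Del79}
(see also \cite{Noot,Commelin}), every admissible $U$ occurs in the homology of
a primitive abelian variety over a finite extension of~$k$, whose adjoint
Mumford--Tate group, with its Hodge structure, is a factor of $G^{\mathrm{ad}}$.
Multiplying $A$ by such a variety, or by a CM variety, changes neither $\g$ nor~$\h$.
So by (F1) and~(F2), admissible modules are irreducible and minuscule for~$\h$.

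We need two facts from $p$-adic Hodge theory.
The Hodge--Tate weights of a representation of~$G_\CC$, for all embeddings
$k\to\Qb_\ell$, are the weights of the conjugates of~$\mu$ \cite{Blasius}.
A character of~$H$ is a Hodge--Tate character of an open subgroup of~$\Gamma_k$,
so it comes from the Serre group \cite[Ch.~III]{SerreAb};
it therefore extends to~$G_\CC$ once $A$ is multiplied by a suitable CM variety.

\begin{lemma}\label{twist}
Let $U$ be admissible, and let $U'$ be an irreducible module for a simple ideal
of~$\g$. If $U\cong U'$ as $\h$-modules, then $U\cong U'$ as $\g$-modules.
\end{lemma}

\begin{proof}
The $H$-modules $\End(U)$ and $\End(U')$ are isomorphic, so they have the same
Hodge--Tate weights, and $U'$ is admissible.
After enlarging $k$ and~$A$, both modules are summands of~$V_\CC$, and
$U\cong U'\otimes\chi$ as $H$-modules for a character $\chi$ of~$G_\CC$.
Comparing weights and Hodge--Tate weights, we see that all conjugates of
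$U'\otimes\chi$ have Hodge types in $\{(-1,0),(0,-1)\}$.
So $U'\otimes\chi$ is a summand of the homology of a complex abelian variety~$A'$
whose motive lies in the category generated by~$A$.
By~\cite{Del82} the $\Aut(\CC/\Qb)$-conjugates of~$A'$ are isogenous to it,
so $A'$ is defined over~$\Qb$. Now apply (F1) to $A\times A'$.
\end{proof}

\topic{Tensor factors}
The following lemma is a variant of an estimate of Oesterl\'e~\cite{Oes}.

\begin{lemma}\label{zeros}
Let $\varphi=\sum a_\alpha t^\alpha\in\ZZ_p[[t_1,\dots,t_m]]$ with
$|a_\alpha|\le p^{-|\alpha|}$. If $\varphi$ has a zero in every class of
$\ZZ_p^m$ modulo~$p^n$, then $|a_\alpha|\le p^{-p^n}$ for all~$\alpha$.
\end{lemma}

\begin{proof}
Scale a nonzero restricted power series~$\varphi$ to have Gauss norm~$1$,
and let $\deg\varphi$ be the degree of its reduction~$\bar\varphi$.
For $y\in\{0,\dots,p-1\}^m$, the number $\deg\varphi(y+pt)$ is at most the
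multiplicity of $\bar\varphi$ at~$y$.
By the Schwartz--Zippel bound, these multiplicities have sum at most
$p^{m-1}\deg\varphi$. A series with a zero has positive degree.
After $n$ iterations we get $p^{nm}\le p^{n(m-1)}\deg\varphi$.
So the Gauss norm is attained at some $\alpha$ with $|\alpha|\ge p^n$.
\end{proof}

\begin{proposition}\label{simple}
The image of $\h$ in each simple ideal of~$\g$ is simple.
\end{proposition}

\begin{proof}
We may assume that $A$ is primitive. Suppose that an irreducible summand
of~$V_\CC$ is a product $U=U_1\otimes U_2$ of modules of dimension $\ge2$
for two complementary ideals of~$\h$.
We reach a contradiction by Schneider's transcendence method.

\step{Step 0: Two idempotents}
After an isogeny and an extension of~$k$, the variety $A$ is principally polarised,
$G_{\ell,k}$ is connected, and $\Delta=\End^0(A_{\bar k})$ and $A[N]$ are defined
over~$k$, for some $N\ge3$ prime to~$\ell$.
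Choose a generic place $v$ with $k_v=\QQ_p$ and $p\nmid2\ell N$,
and let $\pi$ be the Frobenius endomorphism of~$A_v$.
Let $E_0$ be the centre of~$\Delta$, let $E$ be a Galois CM field containing $E_0$
and the eigenvalues of~$\pi$, and let $F$ be its maximal real subfield.

Let $W=E^w$ with the standard hermitian form, where $4\mid w$ and $2w^2>[F:\QQ]$.
By the four squares theorem, the trace form of $W$ over~$E_0$ is standard.
So we may take $B=A\otimes_{E_0}W$ to be a power of~$A$ with the product
polarisation. It carries an action of $\Delta\otimes_{E_0}\End_E(W)$ up to isogeny.
Put $\Delta_E=\Delta\otimes_{E_0}E$.

Choose $\tau_0\colon E\to\Qb_\ell$ above the embedding by which $E_0$ acts on~$U$,
and let $\lambda$ be the place of~$F$ that it induces.
The eigenlines of $\pi$ in~$U$ are the weight lines.
Hence $E_0[\pi]\otimes_{E_0}E$ contains idempotents $\eps$ and~$\eps'$ that act
on~$U$, via~$\tau_0$, as $e_1\otimes1$ and $1\otimes e_2$,
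with $e_1,e_2$ of rank one.
They are self-adjoint, because the Rosati involution is positive.
We view them in $\End^0(B_v)$. Then
\begin{equation}\label{commute}
h\eps h^{-1}\text{ commutes with }\eps'\text{ on }V_\lambda(B),
\quad\text{for all }h\in\rho_\ell(\Gamma_k).
\end{equation}
This is clear on the $\tau_0$-component, and follows on the
$\bar\tau_0$-component by taking adjoints.
The crystalline realisation $\eps_\cris$ does not preserve the Hodge filtration.
Otherwise $\eps$ would lift to~$B$ by Grothendieck--Messing theory,
and so would commute with~$\Gamma_k$.

\step{Step 1: Frames}
Let $X$ be the Siegel moduli space of level~$N$ over $\ZZ_{(p)}$ that contains~$B$.
Let $P\to X$ be the space of symplectic bases of $H_1^\dR$ adapted to the Hodge
filtration, as in~\cite{Fonseca}. We call such bases frames.
The Hodge line bundle is ample on~$X$ and trivial on~$P$, so $P$ is quasi-affine.
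By the Kodaira--Spencer isomorphism, the matrix of the Gauss--Manin connection
trivialises the tangent bundle of~$P$.
So every nonzero $\xi\in\ssp$ is a nowhere vanishing vector field on~$P$.

We write $y\cdot g$ for the resulting local action of $\Sp$:
the frame of $y\cdot g$ is the flat transport of the frame of~$y$, multiplied by~$g$.
For an unramified integral $p$-adic point~$y$ and $\xi\in p^2\ssp(\ZZ_p)$ we have
\begin{equation}\label{flow}
f(y\cdot\exp\xi)=\sum_{j\ge0}(\xi^jf)(y)/j!,
\end{equation}
and flat transport is the crystalline identification.

Fix $y_0\in P(k)$ above~$B$, integral at~$v$.
For $a\in\Sp(V_\ell B)$, let $y(a)\in P(\bar k)$ be the abelian variety
$\ell$-power isogenous to~$B$ with Tate module $aT_\ell B$,
with the transported polarisation, level structure and frame.
This point is integral and unramified above~$v$, and
\begin{equation}\label{galois}
\sigma y(a)=y(ha)=y(hah^{-1})\qquad\text{for }h=\rho_\ell(\sigma).
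\end{equation}

\step{Step 2: Heights}
We claim that if $f$ is a regular function on~$P$ and $\ell^na$ preserves $T_\ell B$,
then $f(y(a))$ has logarithmic height $O(n+1)$.

Take a smooth toroidal compactification of~$X_\QQ$, and an adelic metric on the
canonical extension of $H_1^\dR$. For $y\in P(\Qb)$ let $\eta(y)$ be the
normalised sum over all places of $\log^+$ of the norm of the frame.
Let $h_\omega(y)$ be the height for the Hodge line bundle, which is ample on the
minimal compactification.
The height of $f(y)$ is at most $C(h_\omega(y)+\eta(y))+C'$.
Along a fixed Hecke correspondence, the two pull-backs of $H_1^\dR$ are isomorphic
as filtered flat bundles. The monodromy at the boundary is unipotent, so this
isomorphism extends to the canonical extensions on a smooth compactification of
the correspondence. Thus $h_\omega$ and $\eta$ change by $O(1)$ along it.
By the Cartan decomposition, $y(a)$ is reached from~$y_0$ in $O(n)$ steps along
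finitely many fixed correspondences. This proves the claim.

\step{Step 3: Zariski density}
Let $M$ be the derived group of the centraliser of $\Delta_E$ in $\Sp(H_1(B,\QQ))$,
and put $d=\dim M$. This group is $\QQ$-simple, and
$M_\CC=\prod_\tau\SL(U_\tau\otimes W_\tau)$.
Here $\tau$ runs through a CM type of~$E$, and $U_\tau$ is the irreducible summand
of~$V_\CC$ on which $E_0$ acts by~$\tau$.

Let $\Sigma\subset P_\CC$ be the Zariski closure of the germ $y_0\cdot M(\CC)$.
It is irreducible of dimension~$d$.
Indeed, $G$ normalises~$M$, so $M$ defines a weakly special subvariety~$S$
through~$B$. The $M(\CC)$-translates of the flat frame form an $M$-torsor over a
finite cover of~$S$, which is algebraic because the connection has regular
singularities. In this torsor the adapted frames have codimension $\dim S$.

Let $R=\Res_{F/\QQ}\SU(W)$.
Let $\mathcal B$ be the affine $k$-variety of self-adjoint idempotents of
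$H_1^\dR(A)\otimes_{E_0}E$ that commute with~$\Delta_E$.
For $\beta\in\mathcal B(\CC)$, let $R_\beta\subset M_\CC$ be the image of $R_\CC$
under $g\mapsto\beta\otimes g+(1-\beta)\otimes1$. We claim:
\begin{equation}\label{dense}
\text{if $\beta$ does not preserve the Hodge filtration, then
$y_0\cdot R_\beta$ is Zariski dense in $\Sigma$.}
\end{equation}

By the Ax--Lindemann theorem~\cite{PT}, the Zariski closure $S'$ of the image of
this germ in~$X$ is weakly special.
Its connected monodromy group $M'$ is a semisimple $\QQ$-group normalised by~$G$
\cite{Andre}. The tangent space of~$S'$ is the $(-1,1)$-part of $\m'=\Lie M'_\CC$.
Choose $\tau$ such that the $(-1,1)$-part of $\beta_\tau\in\End(U_\tau)$ is nonzero.
This nilpotent element lies in
\[
 \mathcal C=\{c\in\End(U_\tau): c\otimes\ssl(W_\tau)\subset\m'\}.
\]
The space $\mathcal C$ is $\g$-stable. It is closed under products, since
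$[c\otimes E_{12},c'\otimes E_{23}]=cc'\otimes E_{13}$ for the matrix units of any
basis of~$W_\tau$.
As $U_\tau$ is irreducible, $\mathcal C$ has zero radical and scalar centre.
So it is the endomorphism algebra of a tensor factor of the $\g$-module~$U_\tau$.
But $\g$ acts on $U_\tau$ through a simple ideal, and a tensor product of two
nontrivial modules for a simple Lie algebra is reducible.
Hence $\mathcal C=\End(U_\tau)$, and $\m'\supset\ssl(U_\tau\otimes W_\tau)$.
Since $M$ is $\QQ$-simple, $M'\supset M$.

Only countably many weakly special subvarieties pass through~$B$.
So by Ax--Lindemann again, there is a germ $g(t)$ of an algebraic curve at
$1\in R_\beta$ whose image is Zariski dense in~$S'$.
The Ax--Schanuel theorem \cite[Thm.~A]{BCFN} says that the flat frame along a
Zariski dense germ of a curve has a Zariski closure of dimension at least
$1+\dim M'$. The flat frame is a rational function of $y_0\cdot g(t)$ and $g(t)$.
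So the closure of $y_0\cdot g(t)$ has dimension at least $\dim M'\ge d$.
This proves~\eqref{dense}.

\step{Step 4: An auxiliary function}
Choose regular functions $f_1,\dots,f_d$ on~$P$ over $\ZZ_{(p)}$ that are
algebraically independent on~$\Sigma$.
Let $\mathcal L$ be the set of points $y(a)$ such that $a$ commutes with
$\Delta_E$ and~$\eps'$. Fix a place of $\bar k$ above~$v$.
Let $L$ be a large integer, and put $\delta=1/2d$ and
$\kappa=\lceil L^{1+\delta}\rceil$.
We claim that there is a nonzero $Q\in\ZZ[f_1,\dots,f_d]$, of degree $<L$ in each
variable and with coefficients at most $\exp(L)$ in absolute value, such that
\begin{equation}\label{small}
|Q(y)|_v\le p^{-\kappa}\qquad\text{for all }y\in\mathcal L.
\end{equation}

Let $\phi_1,\dots,\phi_s\in\End(B_v)$ span $\Delta_E+\QQ\eps'$,
and let $\beta_1,\dots,\beta_s$ be their crystalline matrices in the frame of~$y_0$.
Let $e$ be the dimension of the centraliser of the $\beta_j$ in~$\Sp$.
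Since $\eps'\notin E$, we have $e\le d+[F:\QQ]-2w^2<d$.
The reduction of a point of~$\mathcal L$ inherits the endomorphisms~$\phi_j$,
with the same Rosati norms and the same matrices~$\beta_j$.

Points of $P_{\FF_p}$ with $s$ endomorphisms of these Rosati norms form a scheme
of finite type, unramified over~$P$.
Stratify it into finitely many smooth affine schemes~$\mathcal Z$, each closed
in an affine \'etale $P_{\ZZ_p}$-scheme.
The bundle $H_1^\dR$ defines an overconvergent $F$-isocrystal
\cite[Th\'eor\`eme~5]{Berthelot}.
The universal endomorphisms act on its restriction to~$\mathcal Z$ as a convergent
$F$-isocrystal, and this action is overconvergent by Kedlaya's full faithfulness
theorem~\cite{Kedlaya}.
So their matrices $\Psi_j$ in the universal frame are overconvergent functions on
the closed tube of radius~$|p|$ around~$\mathcal Z$, an affinoid dagger space.
They are horizontal: $\Psi_j(y\cdot g)=g^{-1}\Psi_j(y)g$.
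Hence the subspace $\{\Psi_j=\beta_j\text{ for all }j\}$ has dimension at most~$e$.
Every point of~$\mathcal L$ lifts to one of these finitely many subspaces.

By Noether normalisation \cite[\S1]{GK}, the algebra of such a subspace is finite
over the algebra of overconvergent series over~$\QQ_p$ in at most $e$ variables.
Fix module generators $b_1=1,b_2,\dots$, and matrices for multiplication by
the~$f_i$. Their entries converge on a closed polydisc of radius $>1$.
So each of our $L^d$ monomials can be written as $\sum c_jb_j$, with the $c_j$
bounded by $\exp(O(L))$ on that polydisc.
For an integral combination of the monomials, \eqref{small} then follows from
congruences on $O(\kappa^e)$ coefficients of the~$c_j$, each of which ranges over
$\exp(O(\kappa))$ classes. In total there are $\exp(O(L^{d+1/2}))$ classes.
There are at least $\exp(L^{d+1})$ polynomials with coefficients in $[0,\exp(L)]$.
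The pigeonhole principle gives~$Q$.

\step{Step 5: An upper bound}
The group $R(\QQ)$ acts on $B_v$ by the quasi-isogenies
$\eps\otimes\gamma+(1-\eps)\otimes1$.
Choose a uniform open subgroup $R_0=\exp\rr_0$ of $R(\QQ_p)$ such that
$\eps\otimes\rr_0\subset p^2\End(B_v)\otimes\ZZ_p$, and put $R_n=\exp(p^n\rr_0)$.
Consider the $\gamma\in R(\QQ)\cap R_0$ that preserve the level structure and the
lattices $T_qB$ for $q\ne\ell,p$, and whose part at the places above~$\ell$ other
than~$\lambda$ preserves $T_\ell B$.
Since $\SU(W)$ is isotropic at~$\lambda$, they are dense in~$R_0$ by strong
approximation. Fix finitely many of them that generate a dense subgroup~$\Lambda$.

An element $\gamma\in\Lambda$ identifies the reductions of $y_0$ and
$y(\gamma)=y(\gamma_\lambda)$. Comparing frames gives
$y(\gamma)=y_0\cdot\gamma_\cris^{-1}$.
By \eqref{commute} and~\eqref{galois}, all $\Gamma_k$-conjugates of $y(\gamma)$
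lie in~$\mathcal L$.
So if $Q(y(\gamma))\ne0$, its height is at least $\kappa\log p/[k:\QQ]$.
If $\gamma$ has word length~$n$, this height is $O(L(n+1))$ by Step~2.
Hence $Q(y(\gamma))=0$ for all words of length at most $c_1L^\delta$,
with $c_1>0$ independent of~$L$.

The diameter $\theta(n)$ of $R_0/R_n$ for our generators is at most polynomial
in~$n$, by the Solovay--Kitaev argument (compare~\cite{GS}).
Indeed, $\Lie R$ is perfect, so there are $c$ and~$C$ such that every element of
$R_{2n+c}$ is, modulo~$R_{3n}$, a product of $C$ commutators of elements of~$R_n$.
These elements only matter modulo~$R_{2n}$.
Thus $\theta(3n)\le(4C+1)\theta(2n+c)$.

So for some $c_2>0$, the function
\[
 \varphi(\xi)=Q\bigl(y_0\cdot\exp(\eps_\cris\otimes\xi)\bigr),\qquad\xi\in\rr_0,
\]
has a zero in every class modulo $p^n$, with $n\ge L^{c_2}$.
By \eqref{flow} and Lemma~\ref{zeros}, all its Taylor coefficients have absolute
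value at most $p^{-p^{n}}$.

\step{Step 6: A lower bound}
Gabrielov's theorem~\cite{Gab} says that a polynomial of degree $O(L)$, restricted
to a nonsingular trajectory of a polynomial vector field of bounded degree,
either vanishes identically or vanishes to order at most $L^{C}$.
Here $C$ depends only on the dimension.
For $j\le L^C$, expand $((\beta\otimes\xi)^jQ)(y_0)$ as a polynomial in
$\xi\in\Lie R$, and let $a_\nu(\beta)$ be the coefficients.
They are polynomials over~$k$ whose number, degrees and logarithmic heights are
$L^{O(1)}$.

If all $a_\nu$ vanish at $\beta\in\mathcal B(\CC)$, then $Q$ vanishes on
$y_0\cdot R_\beta$. By~\eqref{dense}, $\beta$ then preserves the Hodge filtration.
Fix a $k$-linear form $u$ that vanishes on all endomorphisms preserving the
filtration, with $u(\eps_\cris)\ne0$.
The number of variables is fixed. So the effective Nullstellensatz~\cite{Kollar}
and Cramer's rule give an identity $u^m=\sum b_\nu a_\nu$ on~$\mathcal B$,
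in which $m$ and the degrees and logarithmic heights of the $b_\nu$ are $L^{O(1)}$.
Evaluating at $\eps_\cris$ gives
$\max_\nu|a_\nu(\eps_\cris)|_v\ge\exp(-L^{O(1)})$.
The same lower bound then holds for some Taylor coefficient of~$\varphi$.
For large $L$ this contradicts Step~5.
\end{proof}

\topic{Exceptional factors}
Let $\g_j$ be the simple ideals of~$\g$.
We call $j$ \emph{exceptional} if $\g_j\not\subset\h$.

\begin{lemma}\label{list}
Let $j$ be exceptional. Up to duality $\g_j$ has a unique admissible module~$U_j$,
and $\g_j$ is $\ssl(U_j)$, $\ssp(U_j)$ or $\sso(U_j)$.
As a module for the image of~$\h$, it is one of the following:
$\bigwedge^r$ for $\ssl_m$, with $m\ge5$ and $2\le r\le m-2$;
the spin module of $\sso_{2r+1}$, with $r\ge3$;
a half-spin module of $\sso_{2r}$, with $r\ge5$.
\end{lemma}

\begin{proof}
The image of $\h$ in $\g_j$ is proper.
Otherwise a simple ideal of $\h$ would map isomorphically to~$\g_j$ and
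nontrivially to some other~$\g_{j'}$. Transporting an admissible
$\g_{j'}$-module to~$\g_j$ would contradict Lemma~\ref{twist}.

Let $U$ be any admissible $\g_j$-module.
By Lemma~\ref{twist}, it is self-dual for~$\h$ only if it is self-dual for~$\g$.
So the image of $\h$ is none of $\ssl(U)$, $\ssp(U)$, $\sso(U)$.
The list now follows from Proposition~\ref{simple} and~(F2).
By Dynkin's classification of inclusions of irreducible simple Lie algebras
\cite{Dynkin}, either $\g_j$ is one of these three algebras, or the inclusion is
$\sso_{2r-1}\subset\sso_{2r}$ on a half-spin module, with $r\ge5$.
In the second case both half-spin modules are admissible and they are isomorphic
for~$\h$, which contradicts Lemma~\ref{twist}.
So every admissible module is standard. This gives uniqueness unless
$\g_j=\sso_8$. There it follows from Lemma~\ref{twist}, because $\sso_7$ has only
one irreducible module of dimension~$8$.
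\end{proof}

We call the $U_j$ and their duals, for $j$ exceptional, the
\emph{exceptional modules} of~$A$.
They occur as tensor factors of summands of~$V_\CC$,
and $\Gamma_k$ permutes their isomorphism classes through $\pi_0\mG$.

\topic{Blocks}
Assume now that every admissible module is a summand of~$V_\CC$.
Then $D_\CC$ is the direct product of its almost simple factors~$D_j$.
For exceptional~$j$, the group $D_j$ is $\SL(U_j)$, $\Sp(U_j)$ or $\SO(U_j)$.
By Proposition~\ref{simple}, the simple ideals $\h_i$ of~$\h$ partition the
indices~$j$ into \emph{blocks}~$i$. We have $H^\der=\prod_iH_i$, with
$H_i\subset D_i=\prod_{j\in i}D_j$. Put
\[
 \Phi_i=N_{D_i}(H_i)/H_i.
\]

This group is trivial unless the members of~$i$ are exceptional.
In that case the $\h_i$-modules $U_j$, $j\in i$, are pairwise distinct up to
duality, by Lemma~\ref{twist}.
An automorphism of $\h_i$ that preserves each of them is inner, unless $i=\{j\}$
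and $U_j$ is $\bigwedge^r$ for $\ssl_{2r}$.
By Schur's lemma the centraliser of $H_i$ in~$D_i$ is $Z(D_i)$.
This leaves three kinds of exceptional blocks.
\begin{enumerate}[label=(\alph*)]
\item \emph{Spin blocks}: all $U_j$ are self-dual spin or half-spin modules.
Then $Z(D_i)\subset H_i$, and $\Phi_i=1$.
\item \emph{Middle blocks}: $i=\{j\}$, and $U_j$ is $\bigwedge^r$ for $\ssl_{2r}$.
Then $Z(D_i)\subset H_i$, and $\Phi_i$ embeds in $\mathrm{Out}(\h_i)=\{\pm1\}$.
\item \emph{Unitary blocks}: some $U_j$ is not self-dual.
Let $C_i$ be the torus of scalars on those $U_j$, $j\in i$, that are not self-dual.
At most one $U_j$ is self-dual, and $Z(H_i)$ acts nontrivially on it.
So $\Phi_i=Z(D_i)/Z(H_i)$ is the image of $C_i\cap D_i$.
\end{enumerate}
Let $C=\prod C_i$, over the unitary blocks.
We let the scalar $z$ on~$U_j$ act by $z$, $z^{-1}$ or~$1$ on an irreducible summand
of~$V_\CC$, according as it has $U_j$, $U_j^\vee$ or neither as a tensor factor.
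This embeds $C$ in $\Sp(V_\CC)$. It commutes with~$G$ and with $\End(A_{\bar k})$,
and it is normalised by~$\mG$.

\topic{Finitely generated fields}
Let $k$ be finitely generated again, and spread $A$ out over a variety over a
number field. The first assertion of (F3) remains true.
By Hilbert irreducibility, there is a closed fibre $A_s$ with the same
$\ell$-adic Galois image as~$A$ for one prime~$\ell$ \cite{SerreRibet}.
The identity components then agree for all primes \cite{Hui12}.
Hence $A$ and $A_s$ have the same groups $G_{\ell,k}$ for all~$\ell$,
compatibly with their common group of components.
The connected geometric monodromy group lies in the Mumford--Tate group of~$A_s$.
So by the theorem of the fixed part, $A$ and $A_s$ also have the same group~$G$.
In particular, exceptional modules are defined for~$A$.

\section{Main result}

The Sato--Tate group is a maximal compact subgroup of the complex points of
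$G^1_{\ell,k}=G_{\ell,k}\cap\Sp(V_{\QQ_\ell})$.
We take the conjecture in the form recalled in~\cite{CC},
with a single group for all primes.

\begin{conjecture}[algebraic Sato--Tate]
There are reductive groups $\AST_{K}(A)\subset\GL(V)$ over~$\QQ$,
for the finite extensions $K/k$, and for every~$\ell$ there are isomorphisms
$G^1_{\ell,K}\cong\AST_K(A)_{\QQ_\ell}$, all natural in~$K$.
\end{conjecture}

We say that $A$ satisfies $(*)$ if the following two conditions hold.
\begin{enumerate}[label=$(*_\arabic*)$]
\item No element of $\Gamma_k$ carries an exceptional module that is not self-dual
to its dual.
\item Every exceptional module of the form $\bigwedge^r$ for $\ssl_{2r}$
has a $\Gamma_k$-orbit of odd length.
\end{enumerate}
We will see that the exceptional modules do not depend on the realisation.
If the Mumford--Tate conjecture holds for~$A$, then there are none,
and $(*)$ is vacuous.

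\begin{theorem}
Let $A$ be a polarised abelian variety over a finitely generated field $k\subset\CC$.
\begin{enumerate}[label=(\roman*)]
\item There are reductive groups $\bH_K\subset\GSp(V_{\Qb})$,
for the finite extensions $K/k$, with the following property.
For every prime~$\ell$ and every embedding $\Qb\to\Qb_\ell$, there is
$g_\ell\in\Sp(V)(\Qb_\ell)$ such that
\[
 g_\ell\,G_{\ell,K}\,g_\ell^{-1}=\bH_K\qquad\text{over $\Qb_\ell$, for all }K.
\]
\item If $A$ satisfies $(*)$, then the groups $\bH_K$ can be chosen over~$\QQ$,
and every $g_\ell$ can be chosen in $\Sp(V)(\QQ_\ell)$.
\end{enumerate}
In particular, $(*)$ implies the algebraic Sato--Tate conjecture for~$A$,
with $\AST_K(A)=\bH_K\cap\Sp(V)$.
\end{theorem}

\begin{proof}
By the end of Section~2 we may assume that $k$ is a number field.
All conjugations and twists below commute with the endomorphisms of~$A$.
So we may multiply $A$ by another abelian variety, and project back at the end.

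Using Weil restrictions of primitive varieties, we arrange that every admissible
module is a summand of~$V_\CC$. This does not change the exceptional modules.
Next fix one realisation, and multiply $A$ by Weil restrictions of CM varieties
that realise a basis of the characters of~$H$.
An element of $H\cap D_\CC$ acts trivially on these varieties, so it is killed by
those characters. Thus we may assume that
\begin{equation}\label{centre}
 H\cap D_\CC=H^\der.
\end{equation}
Finally, let $k'/k$ be the Galois extension cut out by $\pi_0G_{\ell,k}$.
We add the Artin motive of~$k'$ to the motive of~$A$, so that
$\mG\subset\GSp(V)\times\Gal(k'/k)$. Lemma~\ref{frob} is unaffected.
Then $G_{\ell,K}$ is the part of $G_{\ell,k}$ that lies above the image
of~$\Gamma_K$, so it is enough to treat $K=k$.

\step{Step 1: The identity components}
Let $\rho$ and $\rho'$ come from two realisations.
We show that $H$ and $H'$ are conjugate under $D(\CC)$.
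By Lemma~\ref{frob}, applied at a generic place of~$k'$,
we may assume that they have a maximal torus~$T$ in common.

The torus $T$ determines the exceptional indices: by Lemma~\ref{list}, they are
the $j$ for which the image of $\Lie T$ in~$\g_j$ is not a Cartan subalgebra.
It determines the blocks: $j\ne j'$ lie in one block exactly when the image of
$\Lie T$ in $\g_j\times\g_{j'}$ is not the product of its projections.
It also determines the roots of each exceptional block.
Indeed, the edges of the weight polytope of~$U_j$ are the roots in types $A$ and~$D$.
In type $B_r$ they are the short roots, which form a system of type $A_1^r$ and
determine the long ones.

So there is an isomorphism $\h_i\to\h_i'$ that is the identity on the common
Cartan subalgebra. On each $U_j$ it is induced by a matrix that is diagonal in a
basis of weight vectors. After scaling, this matrix lies in~$D_j$.
In the self-dual case this holds because the invariant form is unique up to a
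scalar, and because $0$ is not a weight. This proves the claim.
It also follows that \eqref{centre} holds for every realisation.

\step{Step 2: The other components}
We may now assume that $H=H'$. By \eqref{centre} and~(F1),
\[
 \Phi:=N_{G_\CC}(H)/H=\prod_i\Phi_i.
\]
Let $\Gamma_k$ act on this finite abelian group by conjugation through~$\rho$.
The homomorphisms $\rho$ and $\rho'$ agree in $\pi_0\mG$.
So $c(\sigma)=\rho'(\sigma)\rho(\sigma)^{-1}H$ is a continuous cocycle with values
in~$\Phi$. Let $\Gamma_i$ be the stabiliser of the block~$i$,
and let $c_i\colon\Gamma_i\to\Phi_i$ be the $i$-th component of~$c$.

Fix $\sigma\in\Gamma_i$, and consider the Frobenius elements at good places,
prime to both realisations, that have the same image as $\sigma$ in $\Gal(k'/k)$.
By Chebotarev's theorem their images are Zariski dense in $\rho(\sigma)H$
and in $\rho'(\sigma)H$.

Let $i=\{j\}$ be a middle block, with $\h_i=\ssl_{2r}$.
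The characteristic polynomials on~$\g_j$ of the elements of $\rho(\sigma)H$ form a
set of dimension $2r-1$ if $\rho(\sigma)$ acts on $\h_i$ by an inner automorphism,
and of dimension at most~$r$ otherwise.
By Lemma~\ref{frob}, the closure of this set is the same for $\rho$ and~$\rho'$.
Hence $c_i(\sigma)=1$.

Let $i$ be a unitary block. Let $\Gamma_i^+\subset\Gamma_i$ be the subgroup that
acts on $\h_i$ by inner automorphisms. It has index at most~$2$.
The other elements of~$\Gamma_i$ carry each $U_j$, $j\in i$, to its dual,
and act on $C_i$ by inversion.

We claim that $c_i(\sigma)=1$ for $\sigma\in\Gamma_i^+$.
Represent $c_i(\sigma)$ by $z\in Z(D_i)$.
For a Frobenius element $\phi$ as above, write $\rho(\phi)=hu$, where $h\in H_i$
and $u$ centralises~$H_i$. By Schur's lemma $u$ centralises~$D_i$.
By Lemma~\ref{frob}, $\rho'(\phi)=x\rho(\phi)x^{-1}$ for some $x\in G(\CC)$.
Write $x$ as an element of~$Z(\CC)$ times an element of $\prod D_i$,
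and let $x_i$ be the factor in~$D_i$.
Then $c_i(\sigma)$ is the class of $x_ihx_i^{-1}h^{-1}$.
So $h$ is conjugate in $D_i$ to an element of $zH_i$.
The elements $h$ that arise in this way are Zariski dense in~$H_i$.
The image of $zH_i$ in the variety of semisimple conjugacy classes of~$D_i$ is
closed, because it is the image of a coset of a torus.
Therefore it contains the class of~$1$.
So $zh_0=1$ for some semisimple $h_0\in H_i$, and the claim follows.

If $(*_1)$ holds, then $\Gamma_i^+=\Gamma_i$ for all unitary blocks,
so all $c_i$ are trivial.
By Shapiro's lemma $c$ is a coboundary, and $\tilde H$ and $\tilde H'$ are
conjugate under $D(\CC)$.

In general, $c_i$ takes a constant value $z$ on $\Gamma_i\smallsetminus\Gamma_i^+$.
Embed $\Phi_i$ in the torus $C_iH_i/H_i$, and choose a square root $\zeta$ of $z$
there. Then $c_i(\sigma)=\zeta\,\sigma(\zeta)^{-1}$ for all $\sigma\in\Gamma_i$.
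By Shapiro's lemma, $\tilde H$ and $\tilde H'$ are conjugate under
$D(\CC)\,C\subset\Sp(V_\CC)$.

Semisimple subalgebras are rigid, so a conjugate of $H$ under $D(\CC)$ is defined
over~$\Qb$. The group $N_{\mG}(H)/H$ is finite, so the corresponding conjugate
of~$\tilde H$ is defined over~$\Qb$ too.
Every embedding $\Qb\to\Qb_\ell$ extends to an isomorphism $\CC\cong\Qb_\ell$.
This proves~(i).

\step{Step 3: A homogeneous space over $\QQ$}
From now on assume $(*)$.
Let $Y_0$ be the $D(\CC)$-conjugacy class of the subgroup $\tilde H\subset\mG_\CC$.
By Step~2 it is independent of the realisation.
The group $\Aut(\CC)$ permutes the realisations.
So $Y_0$ is an affine homogeneous space defined over~$\QQ$,
and $G_{\ell,k}\in Y_0(\QQ_\ell)$ for every~$\ell$.
For the same reason the torus~$C$, and the product $D^\exc$ of the
exceptional~$D_j$, are defined over~$\QQ$.

By $(*_1)$ the group $\Gamma_k$ permutes a basis of the characters of~$C$.
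So the subgroup $C^\natural$ of $\Gamma_k$-invariants is a torus.
It centralises~$\mG$. Put $D^\natural=D^\exc C^\natural$.
This group acts transitively on~$Y_0$.
The stabiliser of $\tilde H$ in $D^\exc$ is the preimage of $\Phi^{\Gamma_k}$.
The part of $\Phi^{\Gamma_k}$ in the unitary blocks is represented by elements
of~$C^\natural$, since $\Gamma_i$ acts trivially on~$C_i$.
The rest is a product of groups $\{\pm1\}$, one for each $\Gamma_k$-orbit $o$ of
middle blocks with $\Phi_i\ne1$. We remove it by passing to a cover of~$Y_0$.

For a middle block~$i$, let $\Omega_i(\tilde H)$ be the set consisting of the two
irreducible $2r$-dimensional modules of $\h_i=\ssl_{2r}$.
Let $v$ be a generic place of~$k'$.
Evaluation at its Frobenius embeds the weights of~$\h_i$ in $\Qb^\times\otimes\QQ$.
By Lemma~\ref{frob} and Step~1, the image of the set of roots does not depend on
the realisation, provided that $\ell$ is prime to~$v$.
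Let $\Omega_{v,i}$ consist of the two Weyl orbits in $\Qb^\times\otimes\QQ$
that correspond to the two modules.
Then $\Omega_v=\coprod_i\Omega_{v,i}$ is a double cover of the set of middle blocks,
with an action of $\Gal(\Qb/\QQ)$.
For $\ell$ prime to~$v$, it is isomorphic over~$\QQ_\ell$ to the double cover
$\coprod_i\Omega_i(G_{\ell,k})$.
Such a cover amounts to a family of quadratic characters of number fields.
So by Chebotarev's theorem its isomorphism class does not depend on~$v$.
Using a second place, we see that for \emph{every}~$\ell$
\begin{equation}\label{orient}
 \Omega_v\cong\coprod\nolimits_i\Omega_i(G_{\ell,k})\qquad\text{over }\QQ_\ell.
\end{equation}

A \emph{marking} of $\tilde H\in Y_0$ is a choice, for each orbit $o$ as above,
of an element of the contracted product over $i\in o$ of the $\{\pm1\}$-torsors
$\mathrm{Isom}(\Omega_{v,i},\Omega_i(\tilde H))$.
Marked subgroups form a finite \'etale cover $Y\to Y_0$ over~$\QQ$.
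The factor $\{\pm1\}$ that belongs to~$o$ acts on this product through
$(\pm1)^{|o|}$, and $|o|$ is odd by~$(*_2)$.
So $Y$ is homogeneous under~$D^\natural$, with the connected reductive stabiliser
\[
 J=C^\natural\cdot\prod_{i\text{ exceptional}}H_i.
\]
By \eqref{orient}, each $G_{\ell,k}$ lifts to a point $y_\ell\in Y(\QQ_\ell)$.

These points are integral for large~$\ell$.
To see this, fix $y\in Y(\Qb)$, and write $y_\ell=xy$ with $x\in D^\exc(\Qb_\ell)$.
For large $\ell$ the identity components attached to $y$ and $y_\ell$ both have
reductive closures over~$\Zb_\ell$, by~(F4).
Any two reductive models over $\Zb_\ell$ of a semisimple group are conjugate.
So after multiplying $x$ by an element of $\prod H_i$, it carries one model of
$\prod H_i$ to the other.
A minuscule module has only one stable lattice up to scaling, and $x$ has
determinant~$1$ on each~$U_j$. Hence $x\in D^\exc(\Zb_\ell)$, and $y_\ell$ is integral.

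\step{Step 4: Descent}
Let $\mathcal X$ be the gerbe over~$\QQ$ of $D^\natural$-torsors with an
equivariant map to~$Y$. Its band is given by~$J$.
Each $y_\ell$ defines an object over~$\QQ_\ell$, with trivial torsor.
We show that these come from one object over~$\QQ$.

Complex conjugation fixes each $\g_j$ and carries $U_j$ to its dual, because
$D_\RR$ is an inner form of a compact group.
It exchanges the two elements of each $\Omega_{v,i}$, because the roots take values
of absolute value~$1$ at Frobenius.
By \eqref{orient} and Chebotarev's theorem, $\Omega_v$ gives the Galois action on
the Dynkin diagrams of the middle blocks of the band.
It follows that over~$\RR$ the band is that of a compact group.

Let $T$ be a maximal torus of this compact group.
The class of $\mathcal X_\RR$ differs from the neutral one by an element of
$H^2(\RR,Z(J))$. This element comes from $H^1(\RR,T/Z(J))$, since $H^2(\RR,T)=0$.
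So $\mathcal X$ has an object over~$\RR$, and thus at every place.
The torus $J/J^\der$ is anisotropic over~$\RR$, so its $H^2$ satisfies the Hasse
principle. Under this condition Borovoi \cite[\S6]{Borovoi} proved that a locally
neutral gerbe with connected band is neutral.
Let $x_0$ be an object over~$\QQ$, with automorphism group~$J_0$.

Compared with $x_0$, the point $y_\ell$ gives a class in $H^1(\QQ_\ell,J_0)$.
This class is trivial for large~$\ell$, by integrality and Lang's theorem.
Kottwitz \cite[Prop.~2.6]{Kottwitz} gives an exact sequence
\[
 H^1(\QQ,J_0)\longrightarrow H^1(\RR,J_0)\oplus\bigoplus_\ell H^1(\QQ_\ell,J_0)
 \longrightarrow\bigl(\pi_1(J_0)_{\Gal(\Qb/\QQ)}\bigr)_{\mathrm{tors}}.
\]
The group $J_{0,\RR}$ has a compact maximal torus~$T$, and
$H^1(\RR,T)=X_*(T)_{\Gal(\CC/\RR)}$ maps onto the last term.
So a suitable class at the real place cancels the sum of the finite ones.
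Twisting $x_0$ by the resulting global class, we get an object of
$\mathcal X(\QQ)$ that is isomorphic to $y_\ell$ for every~$\ell$.

This object consists of a $D^\natural$-torsor and a marked $\QQ$-subgroup $\bH$ of
the twist of~$\mG$ by that torsor. For every $\ell$ the torsor has a trivialisation
over~$\QQ_\ell$ that carries $\bH$ to $G_{\ell,k}$.
The group $\bH$ acts by similitudes on the twist of the homology of the original
abelian variety. This twist is a symplectic space over~$\QQ$ of the same dimension,
so it is isomorphic to the untwisted space.
Fix such an isomorphism. The trivialisations then become the required elements
$g_\ell\in\Sp(V)(\QQ_\ell)$. This proves~(ii).
\end{proof}

\begin{remark}
If the Mumford--Tate conjecture holds for~$A$, then $Y$ is a point, and the proof
gives $\bH_k=\mG$ and $g_\ell=1$, as in~\cite{CC}.
In general we only obtain conjugacy.
We do not claim that $G_{\ell,k}$ itself is defined over $\QQ$ inside $\GL(V)$.

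Without $(*)$, the stabiliser in Step~3 can be disconnected.
One would then have to show that certain local torsors under its group of components
come from a global one. We do not know how to do this.
\end{remark}

\section{Unconditional instances of the algebraic Sato--Tate conjecture}

Part (i) of the theorem already gives what is needed to state the Sato--Tate conjecture.

\begin{corollary}
Let $A$ be an abelian variety of dimension~$g$ over a finitely generated field $k$
of characteristic~$0$.
\begin{enumerate}[label=(\alph*)]
\item Up to conjugacy in $\mathrm{USp}(2g)$, the Sato--Tate group of~$A$ is
independent of~$\ell$ and of the embedding $\QQ_\ell\to\CC$.
\item For all $n$ and~$r$, the dimension of
$H^{2r}(A^n_{\bar k},\QQ_\ell(r))^{\Gamma_k}$ is independent of~$\ell$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both depend only on the conjugacy class of $\tilde H$ under $\Sp(V_\CC)$.
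\end{proof}

Condition $(*)$ can often be checked without knowing the monodromy group.

\begin{corollary}
The algebraic Sato--Tate conjecture holds for $A/k$ in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $\End(A_{\bar k})=\ZZ$.
\item The group $\Gamma_k$ acts on the Dynkin diagram of the Mumford--Tate group,
via $\pi_0\mG$, through a group of odd order.
\item $\dim A\le99$, and $\Gamma_k$ acts on the centre of $\End^0(A_{\bar k})$
through a group of odd order.
\item $\dim A\le9$; or $\dim A\le19$ and $A_{\bar k}$ has no factor of type~IV.
\end{enumerate}
\end{corollary}

\begin{proof}
If all $\Gamma_k$-orbits of exceptional modules have odd length, then $(*)$ holds.
Indeed, duality would be an involution without fixed points on an orbit that
violates~$(*_1)$. Exceptional modules correspond to vertices of the Dynkin diagram,
so (b) follows.

In case (a), $V_\CC$ is irreducible, and is the tensor product of one module for
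each~$\g_j$. The Hodge cocharacter is nontrivial in only one factor,
so $\Gal(\Qb/\QQ)$ permutes the factors transitively.
Their number is odd, because $V$ is symplectic.
The action of $\Gamma_k$ commutes with that of $\Gal(\Qb/\QQ)$.
So its orbits have equal length, which is therefore odd.

The modules that appear in $(*)$ either are not self-dual and have dimension at
least~$10$, or have dimension at least~$20$.
If an irreducible summand of $V_\CC$ has two of them as tensor factors,
then $\dim V\ge200$.
So in case~(c) each summand has at most one, and the action of $\Gamma_k$ on these
modules is induced by its action on the centre of $\End^0(A_{\bar k})$.
The orbits then have odd length.

If $\dim A\le9$, there are no such modules.
Without factors of type~IV all of them are self-dual, and an orbit of even length
forces $\dim V\ge40$. This proves~(d).
\end{proof}

The cases known earlier rest on the Mumford--Tate conjecture.
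Banaszak and Kedlaya~\cite{BK1} treated abelian varieties whose monodromy is
explained by their endomorphisms.
The theorem of~\cite{CC} extended this to all cases in which the Mumford--Tate
conjecture is known, such as those of Pink~\cite{Pink} and Vasiu~\cite{Vasiu}
and their products~\cite{Commelin}.
For $\End(A_{\bar k})=\ZZ$, Pink's theorem leaves out the dimensions
$4,10,16,32,\dots$, whereas case~(a) has no exceptions.

There are also earlier results on the identity components that avoid the
Mumford--Tate conjecture.
Larsen and Pink~\cite{LP} studied compatible systems on a set of primes of density
one. For $\End(A_{\bar k})=\ZZ$, Pink \cite[Thm.~5.13]{Pink} found a common
$\QQ$-form of the identity components on such a set.
Hui~\cite{Hui18} obtained common forms for connected, absolutely irreducible
systems under further hypotheses.
Our use of Frobenius tori in Step~1 comes from Serre and from these papers,
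and the gluing by Galois cohomology in Step~4 is in the spirit of~\cite{Hui18}.
Over function fields of positive characteristic, the analogue of part~(i) is due to
Chin~\cite{Chin} for the identity components, and Drinfeld~\cite{Drinfeld}
treated disconnected semisimple groups.

\end{document}
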